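# The quantum McKay correspondence for all Kleinian and polyhedral singularities, in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gromov–Witten crepant resolution conjecture for $[\mathbb C^2/G]$ and $[\mathbb C^3/G]$, where $G$ is any finite subgroup of $SU(2)$ or $SO(3)$ respectively. The result holds in every genus, as an identity of classes on $\overline M_{g,n}$. Its genus zero part completes the proof of two conjectures of Bryan and Gholampour. The argument is uniform in the Dynkin type and needs no computer calculation.

## 1. Introduction

Let $G$ be a nontrivial finite subgroup of $SU(2)$ (put $d=2$) or of $SO(3)$ (put $d=3$). Let $V=\mathbb C^d$ and $\mathcal X=[V/G]$, and let $Y=G\text{-Hilb}(V)$ be the standard crepant resolution of $V/G$. The torus $T=\mathbb C^*$ acts by scaling $V$, with equivariant parameter $t$.

The fibre of $Y$ over $0$ is a union of smooth rational curves $C_\rho$, indexed by the nontrivial irreducible representations $\rho$ of $G$. The module $H_T^*(Y)$ has a basis $1,\phi_\rho$, where $\phi_\rho\cdot C_\sigma=\delta_{\rho\sigma}$ and $\int_Y\phi_\rho=0$. The Chen–Ruan cohomology of $\mathcal X$ has a basis $\mathbf 1_h$ indexed by conjugacy classes $[h]$. Define $L(\mathbf 1_1)=1$ and, for $h\ne1$,

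$$L(\mathbf 1_h)=\sum_\rho L_{\rho h}\phi_\rho,\qquad L_{\rho h}=\frac{i\,|[h]|}{|G|}\sqrt{d-\chi_V(h)}\;\chi_\rho(h^{-1}).$$

For $x=\sum_{[h]\ne1}x_h\mathbf 1_h$ put

$$q_\rho(x)=\exp\Big(\frac{2\pi i\dim\rho}{|G|}+\sum_{[h]\ne 1}L_{\rho h}x_h\Big),\qquad q^{\rm o}=q(0).$$

Let $\Omega^Y_{g,n}$ and $\Omega^{\mathcal X}_{g,n}$ be the equivariant Gromov–Witten classes in $H^*(\overline M_{g,n})[t^{\pm1}]$. The former are power series in Novikov variables $q_\rho$. With $p_m$ the map forgetting the last $m$ points, set

$$\Omega^{\mathcal X,x}_{g,n}(a_1,\dots,a_n)=\sum_{m\ge0}\frac1{m!}\,p_{m*}\,\Omega^{\mathcal X}_{g,n+m}(a_1,\dots,a_n,x,\dots,x).$$

**Theorem.** *For every such $G$ and all $g,n$ with $2g-2+n>0$, the series $\Omega^Y_{g,n}$ is the expansion of a rational function of $q$ that is regular at $q^{\rm o}$. Moreover*

$$\Omega^{\mathcal X,x}_{g,n}(a_1,\dots,a_n)=\Omega^Y_{g,n}(La_1,\dots,La_n)\big|_{q=q(x)}.$$

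The case $(g,n)=(0,3)$ is the Bryan–Graber form [BGr] of Ruan's crepant resolution conjecture, with the change of variables conjectured by Bryan and Gholampour [BG1, Conj. 11], [BG2, Conj. 4]. They write $\chi_\rho(h)$ for our $\chi_\rho(h^{-1})$; the two choices differ by the symmetry $\rho\mapsto\rho^*$ of the Dynkin diagram. Section 6 gives the resulting closed formulas and the correspondence for descendants.

### Previous results

To my knowledge, the best earlier results are these.

| $G$ | Genus zero | All genera |
|---|---|---|
| Cyclic | Coates–Corti–Iritani–Tseng [CCIT] | Zhou [Zh]; Brini–Cavalieri–Ross [BCR] |
| Binary dihedral in $SU(2)$ | Hu [Hu] | Brini–Ma [BM], October 2026 |
| Types $E_6,E_7,E_8$ in $SU(2)$ | Open; ring isomorphism at $x=0$ by Li–Perroni [LP], September 2026 | Open |
| Dihedral in $SO(3)$ | [Hu]; order 4 in [BG3] | Order 4 only, with a Calabi–Yau torus [BC] |
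| Tetrahedral in $SO(3)$ | Bryan–Gholampour [BG3] | Open |
| Octahedral, icosahedral in $SO(3)$ | Open | Open |

The Theorem settles every open entry, including higher genus for all dihedral groups. The papers [BCR, BM] also identify the descendant correspondence with a $K$-theoretic one. I do not address that refinement.

### Method

The starting idea is from [BCR]. A semisimple theory is determined by its $R$-matrix, and at the orbifold point that matrix should be the Stirling series of a hypergeometric special value. In [BCR, BM] the genus zero correspondence is an input. Here it is an output, and two new steps are needed.

1. We find a line through the orbifold point along which the equation for $R$ reduces to Gauss's hypergeometric equation. The poles of the quantum product at the two ends of a segment of this line determine $R$ up to diagonal constants. Bailey's formula at the midpoint gives the Kleinian orbifold. Gauss's formula at an endpoint gives the polyhedral one (Sections 3 and 4).
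2. We remove the diagonal constants using the polynomiality of the shift operator and the connectedness of the McKay graph (Section 5).

## 2. Background

By homogeneity we may set $t$ equal to any nonzero number. We take $t=1$ unless stated otherwise, and always write $\nu=-t/z$.

### 2.1 Semisimple cohomological field theories

Let $\Omega$ be a cohomological field theory (CohFT) with unit on $(H,\eta)$, whose product $*$ is semisimple. Its *normalized idempotents* $e_i$ form an orthonormal basis with $e_i*e_j=\delta_{ij}e_i/\eta(1,e_i)$. Let $\Psi$ be the matrix with columns $e_i$. We use the following results of Givental and Teleman [Gi, Te].

**(T1)** There is a unique matrix series $R=1+R_1z+\cdots$ with $R(z)R(-z)^{\mathsf T}=1$ whose Givental action on the Frobenius algebra $(H,\eta,*)$ gives $\Omega$. The action is a finite graph sum for each $(g,n)$.

Conversely, an entry of $R_k$ is obtained by applying a universal linear functional to $\Omega_{g,2}(e_i,e_j)$, for $g\gg k$, and multiplying by a power of $\eta(1,e_j)$. The functional extracts the coefficient of $\psi_1^k$ in the stable cohomology of $M_{g,2}$. So $R$ is defined over any ring over which $\Omega$ and the $e_i$ are defined, and it is compatible with ring homomorphisms.

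**(T2)** When the theory is shifted along its Frobenius manifold, $R$ satisfies

$$z(dR+\Theta R)=[du,R],\qquad \Theta=\Psi^{-1}d\Psi. \tag{1}$$

Here $du=\operatorname{diag}(du_i)$, and the closed form $du_i$ sends $a$ to the eigenvalue of $a*$ on $e_i$.

The matrix $\Theta$ is antisymmetric, and (1) gives

$$\Theta=[du,R_1],\qquad [du,R_{k+1}]=(d+\Theta)R_k,\qquad d(R_k)_{ii}=-(\Theta R_k)_{ii}. \tag{2}$$

Solutions of (1) in $1+O(z)$ exist locally and continue along paths in the semisimple locus. They are unique up to right multiplication by a constant diagonal series. Taking a trace in (1) shows that $\det R$ is constant.

For $Y$, the divisor equation identifies shifting with rescaling $q$. So we regard (1) as an equation on the torus with coordinates $q_\rho$. A divisor class $a$ acts there as the vector field $\partial_a$ with $\partial_aq^\beta=(a\cdot\beta)q^\beta$.

### 2.2 The orbifold

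Write Stirling's expansion as

$$\Gamma(\nu+1-w)\sim\sqrt{2\pi}\,\nu^{\nu+\frac12-w}e^{-\nu}\gamma_w(\nu),\qquad \gamma_w(\nu)=\exp\sum_{k\ge1}\frac{B_{k+1}(w)}{k(k+1)\nu^k}.$$

Then $\gamma_1=\gamma_0$ and $\gamma_0(\nu)\gamma_0(-\nu)=1$.

Identify $\mathbf 1_h$ with the indicator function of $[h]$. The Frobenius algebra of $\mathcal X$ is then the algebra of class functions under convolution, with

$$\eta(a,b)=|G|^{-1}\sum_ha(h)b(h^{-1}).$$

Its normalized idempotents are the characters $\chi_\rho$ [JK].

Let $h$ have eigenvalues $e^{2\pi iw_j(h)}$ on $V$, with $0\le w_j(h)<1$. By Tseng's quantum Riemann–Roch theorem [Ts] (see also [LZ]), the $R$-matrix of $\Omega^{\mathcal X}$ is

$$R^{\mathcal X}=\text{pointwise multiplication by }\ h\mapsto\prod_{j=1}^d\gamma_{w_j(h)}(\nu), \tag{3}$$

written in the basis $\chi_\rho$. This holds for classes, since it comes from the Grothendieck–Riemann–Roch formula for the Chern character of the index bundle. Likewise, by Mumford's formula, $\mathbb C^d$ with weights $m_jt$ has $R=\prod_j\gamma_0(m_j\nu)$.

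### 2.3 The resolution

For $d=2$, the lattice $H_2(Y,\mathbb Z)$ is an ADE root lattice with simple roots $C_\rho$ and positive roots $\Phi^+$. The intersection form is minus the Cartan form, and $\eta(1,1)=1/|G|$. By [BG1, Thm. 1], for $a,b,c$ in the span of the $\phi_\rho$,

$$\eta(a*b,c)=\sum_{\beta\in\Phi^+}(a\cdot\beta)(b\cdot\beta)(c\cdot\beta)\,\frac{1+q^\beta}{1-q^\beta}. \tag{4}$$

For $d=3$, let $\hat G\subset SU(2)$ be the preimage of $G$ and let $\hat Y$ be the minimal resolution of $\mathbb C^2/\hat G$. Call a representation of $\hat G$ *even* or *odd* according to the sign by which $-1$ acts.

Boissière and Sarti [BS] construct a morphism $f:\hat Y\to Y$ that is birational onto the divisor $x_1^2+x_2^2+x_3^2=0$. It contracts the odd curves and maps the even ones isomorphically to the $C_\rho$. By [BG2, Thm. 1], each $\beta\in\Phi^+$ with $f_*\beta\ne0$ contributes $\frac12$ to the genus zero Gopakumar–Vafa invariant of $f_*\beta$. There are no other contributions in any genus.

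The map $f$ is equivariant when $t_Y=2t_{\hat Y}$, and $\int_Y=(2t_Y)^{-1}\int_{\hat Y}f^*$. Comparing with (4) gives the following.

**Lemma 1.** *Take $t_{\hat Y}=1$ and $t_Y=2$. Then $f^*$ identifies the cohomology of $Y$ with the space $H'$ of classes on $\hat Y$ of degree zero on all odd curves. The pairing and three-point function of $Y$ are $\frac14$ of those of $\hat Y$, restricted first to $H'$ and then to the subtorus $\{q_\rho=1:\rho\text{ odd}\}$.*

## 3. The quantum product along a line

In this section and the next, $\hat G\subset SU(2)$ is any finite subgroup containing $-1$, and we work on $\hat Y$. Let $H$ be the space of class functions on $\hat G$. Let $\theta(h)\in[0,\pi]$ be such that $h$ has eigenvalues $e^{\pm i\theta(h)}$, and put

$$\mu=\tfrac12-\tfrac\theta\pi,\qquad \kappa=2i\sin\tfrac\theta2,\qquad (Ja)(h)=a(-h),\qquad P_\pm=\tfrac12(1\pm J),\qquad N=\pi\mu J.$$

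Functions of $\theta$ act on $H$ by pointwise multiplication. We have $J\mu=-\mu J$, so $N$ is antisymmetric and $N^2=-\pi^2\mu^2$. From now on $\rho$ may be trivial. Write $J\chi_\rho=\epsilon_\rho\chi_\rho$ and $d_\rho=\dim\rho$.

By the McKay correspondence, the virtual characters with the form $\eta((2-2\cos\theta)\alpha,\beta)$ make up the affine root lattice. Its simple roots are the $\chi_\rho$, and its null root is the regular character $\delta$. The quotient by $\delta$ is $H_2(\hat Y,\mathbb Z)$.

Identify $H$ with the cohomology of $\hat Y$ by $L$. Then $a\cdot\alpha=\eta(a,\kappa\alpha)$. Since $\kappa^2=-(2-2\cos\theta)$, this identification is an isometry.

Consider the line

$$q^\alpha=e^{2\pi iZ_s(\alpha)},\qquad Z_s(\alpha)=\frac{\alpha(1)+s\,\alpha(-1)}{|\hat G|},\qquad -1\le s\le1.$$

Its tangent vector is $\partial_s=\pi\,\mathbf 1_{-1}$. The point $s=0$ is $q^{\rm o}$ for $\hat G$. Under Lemma 1, the point $s=1$ is $q^{\rm o}$ for $\hat G/\{\pm1\}$.

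The product has a pole exactly where $Z_s$ vanishes on a real affine root. This does not happen for $|s|<1$. Simple roots of equal parity are orthogonal. Hence the positive roots killed by $Z_1$ are exactly the odd simple roots, and those killed by $Z_{-1}$ are exactly the even ones.

Let $S^k$ be the character of $\operatorname{Sym}^k\mathbb C^2$, with $S^{-1}=0$. The next lemma is a form of the classical description of preprojective and preinjective roots [DR].

**Lemma 2.** *The positive real affine roots with $\alpha(-1)\ne0$ are the characters $\chi_\rho(S^k+S^{k-1})$, for $k\ge0$. Each occurs exactly once.*

*Proof.* Split $\alpha=\alpha_++\alpha_-$ by parity. Let $r_\pm$ be the product of the simple reflections of parity $\pm$. It replaces $\alpha_\pm$ by $S^1\alpha_\mp-\alpha_\pm$. Since $S^1S^k-S^{k-1}=S^{k+1}$, applying $r_+$ and $r_-$ alternately to $\chi_\rho$, starting with the opposite parity, produces the listed characters.

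Conversely, let $\alpha$ be a non-simple positive real root with, say, $\dim\alpha_+>\dim\alpha_-$. Then $r_+\alpha$ is a positive root of smaller dimension whose odd part is the larger one. By induction $\alpha$ is on the list.

Finally, $\alpha(1)=(2k+1)d_\rho$ and $\alpha(-1)=(-1)^k\epsilon_\rho d_\rho$. These determine $k$ and $\epsilon_\rho$, and undoing the reflections determines $\rho$. ∎

**Lemma 3.** *For $|s|<1$,*

$$\mathbf 1_{-1}*\;=\;-\tan\frac{\pi s}2+\frac{\sin(\pi s\mu)+\cos(\pi s\mu)J}{\cos(\pi s/2)}\;=\;-\tan\frac{\pi s}2+\frac{e^{sN/2}Je^{-sN/2}}{\cos(\pi s/2)}. \tag{5}$$

*Proof.* The second equality follows from $JN=-NJ$ and $e^{sN}=\cos(\pi s\mu)+\sin(\pi s\mu)J$. Both sides of the first are self-adjoint and send $\mathbf 1_1$ to $\mathbf 1_{-1}$. So it suffices to compare them as bilinear forms on functions $a,b$ vanishing at $1$.

We have $(1+q^\beta)/(1-q^\beta)=i\cot\pi Z_s(\beta)$. The partial fraction expansion of the cotangent turns (4) into

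$$\eta(\mathbf 1_{-1}*a,b)=\frac i\pi\sum_\alpha\frac{(\mathbf 1_{-1}\cdot\alpha)(a\cdot\alpha)(b\cdot\alpha)}{Z_s(\alpha)}.$$

The sum is over positive real affine roots, with the strings $\beta+n\delta$ and $-\beta+n\delta$ summed together. Only the roots of Lemma 2 contribute. We may sum in order of increasing $k$: the number $|\alpha(-1)|$ is constant on such a pair of strings, so a bound on $k$ truncates both at the same dimension.

Put $m=2k+1$ and $\sigma=(-1)^k\epsilon_\rho$. For the root indexed by $(\rho,k)$,

$$\kappa\alpha=2i\chi_\rho\sin\frac{m\theta}2,\qquad \frac{\mathbf 1_{-1}\cdot\alpha}{Z_s(\alpha)}=\frac{2i\sigma}{m+\sigma s}.$$

Sum over $\rho$ of each parity by orthogonality of characters. Using $J\sin\frac{m\theta}2=(-1)^k\cos\frac{m\theta}2\,J$, we get

$$\begin{aligned}\eta(\mathbf 1_{-1}*a,b)&=\frac8\pi\sum_{k\ge0}\sum_\pm\frac{\pm(-1)^k}{m\pm(-1)^ks}\;\eta\Big(a\sin\tfrac{m\theta}2,\;P_\pm\big(b\sin\tfrac{m\theta}2\big)\Big)\\&=\frac4\pi\sum_{m\text{ odd}}\eta\Big(a,\;\frac{-s(1-\cos m\theta)+m\sin(m\theta)J}{m^2-s^2}\,b\Big).\end{aligned}$$

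Now apply the Fourier series

$$\frac4\pi\sum_{m\text{ odd}}\frac{s\cos m\theta}{m^2-s^2}=\frac{\sin\pi s\mu}{\cos(\pi s/2)},\qquad \frac4\pi\sum_{m\text{ odd}}\frac{m\sin m\theta}{m^2-s^2}=\frac{\cos\pi s\mu}{\cos(\pi s/2)}.$$

The first holds for $0\le\theta\le\pi$ and the second for $0<\theta<\pi$. This suffices, because $h=\pm1$ contribute nothing to the $J$ term when $a(1)=b(1)=0$. ∎

Define the orthonormal basis

$$e_\rho(s)=e^{sN/2}\chi_\rho=\big(\cos\tfrac{\pi s\mu}2+\epsilon_\rho\sin\tfrac{\pi s\mu}2\big)\chi_\rho.$$

At the endpoints,

$$e_\rho(-\epsilon_\rho)=\sqrt2\,\sin\tfrac\theta2\;\chi_\rho,\qquad e_\rho(\epsilon_\rho)=\sqrt2\,\cos\tfrac\theta2\;\chi_\rho. \tag{6}$$

On $[-1,1]$, the number $\eta(1,e_\rho(s))$ vanishes only at $s=-\epsilon_\rho$.

**Lemma 4.** *For $|s|<1$ the quantum product is semisimple, with normalized idempotents $e_\rho(s)$.*

*Proof.* By (5), the spaces $H_\pm(s)=e^{sN/2}P_\pm H$ are the eigenspaces of $\mathbf 1_{-1}*$, so they are ideals. As $s\to1$, formula (4) gives

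$$(1-s)\,a*b\longrightarrow\frac{i|\hat G|}\pi\sum_{\rho\text{ odd}}\frac{(a\cdot\chi_\rho)(b\cdot\chi_\rho)}{d_\rho}\;\kappa\chi_\rho.$$

For odd $\rho$, the vectors $\kappa\chi_\rho$ are proportional to $e_\rho(1)$ by (6). So for generic $a$ the limit operator has distinct eigenvalues on them. Hence $H_-(s)$ is semisimple for $s$ near $1$, and its idempotent lines tend to the lines $\mathbb Ce_\rho(1)$.

If $e_i,e_j$ are normalized idempotents of $H_-(s)$, then $\partial_su_i=\partial_su_j$. The identity $\Theta=[du,R_1]$, which also holds within any semisimple factor, gives $\eta(\partial_se_i,e_j)=0$. Explicitly, pairing $\partial_s(a*)=\partial_a(\partial_s*)$ with $e_i$ and $e_j$, for $i\ne j$, yields

$$(\partial_au_i-\partial_au_j)\,\eta(\partial_se_i,e_j)=(\partial_su_i-\partial_su_j)\,\eta(\partial_ae_i,e_j)=0.$$

Since $N$ exchanges $P_+H$ and $P_-H$, the derivative of $e^{-sN/2}e_i\in P_-H$ is orthogonal to $P_-H$. It is therefore zero.

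Thus near $s=1$ the $e_i$ are the vectors $\pm e_\rho(s)$ with $\rho$ odd. The identities $\eta(1,e_\rho)\,e_\rho*e_\sigma=\delta_{\rho\sigma}e_\rho$ extend to $(-1,1)$ by analyticity. The same argument at $s=-1$ treats $H_+(s)$. ∎

At $s=0$ this recovers the ring isomorphism of [LP] for $\hat G$.

## 4. The $R$-matrix at the orbifold points

Let $E_\rho$ be the diagonal matrix unit with index $\rho$.

**Lemma 5.** *Let $p$ be the endpoint $s=1$, and let $R$ solve (1) near the open segment. The normalized idempotents and all $R_k$ extend holomorphically to a neighbourhood of $p$ in the torus. For odd $\rho$, on the wall $q^{\chi_\rho}=1$, the vector $e_\rho$ is constant and $[E_\rho,R]=0$. The same holds at $s=-1$ for even $\rho$.*

*Proof.* For odd $\rho$ put $y_\rho=\log q^{\chi_\rho}$, vanishing at $p$. Consider the vector fields $y_\rho\kappa\chi_\rho$ and the constant fields in $H'$. By (4) and orthogonality of the odd simple roots, multiplication by each of them is holomorphic near $p$.

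On $y_\rho=0$, multiplication by $y_\rho\kappa\chi_\rho$ is a nonzero multiple of the orthogonal projection onto $\kappa\chi_\rho$. By Lemma 4 and continuity, all these operators are diagonal at $p$ in the basis $e_\sigma(1)$. For even $\sigma$, the eigenvalue of $a\in H'$ is $\eta(a,e_\sigma(1))/\eta(1,e_\sigma(1))$. These functionals are distinct, since the even $e_\sigma(1)$ form a basis of $H'$.

So multiplication by a generic linear combination $\zeta$ of our fields has simple spectrum at $p$. Its normalized eigenvectors extend the $e_\sigma$. Hence $\Theta$ is holomorphic, and $\zeta(u_i)-\zeta(u_j)$ is invertible near $p$ for $i\ne j$.

Now use (2) inductively. Contracting the second equation with $\zeta$ extends the off-diagonal entries of $R_{k+1}$, and integrating the third extends the diagonal entries.

Finally, contract (1) with $y_\rho\kappa\chi_\rho$ and set $y_\rho=0$. The left side vanishes, and the right side is a nonzero multiple of $[E_\rho,R]$. The proof at $s=-1$ is identical. ∎

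**Proposition 6.** *Let $G$ be as in the Theorem. The quantum product of $Y$ is regular at $q^{\rm o}$, and $L$ is an isomorphism of Frobenius algebras there. Every solution of (1) near $q^{\rm o}$ satisfies $R(q^{\rm o})=R^{\mathcal X}D$ for some diagonal series $D=1+O(z)$.*

*Proof.* **Step 1: solving along the line.** Regard matrices as operators on $H$ through the basis $\chi_\rho$. By Lemmas 3 and 4, equation (1) restricts to

$$z\Big(R'+\tfrac12NR\Big)=\frac{\pi}{\cos(\pi s/2)}\,[J,R]. \tag{7}$$

We look for a solution with $RP_+=(F_0+F_1)P_+$, where $F_0(s,\mu)$ is even in $\mu$ and $F_1(s,\mu)$ is odd. With $y=\pi(1-s)/2$, equation (7) becomes

$$\partial_yF_0=-\mu F_1,\qquad -\partial_yF_1+\mu F_0=\frac{4\nu}{\sin y}F_1.$$

Put $\xi=\sin^2(y/2)$ and $c=2\nu+\frac12$. Eliminating $F_1$ gives

$$\xi(1-\xi)\,\partial_\xi^2F_0+(c-\xi)\,\partial_\xi F_0+\mu^2F_0=0.$$

So we may take

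$$F_0={}_2F_1(\mu,-\mu;c;\xi),\qquad F_1=\frac{\mu\sin y}{2c}\,{}_2F_1(1+\mu,1-\mu;c+1;\xi).$$

We expand these series termwise in $1/\nu$. For $0\le\xi\le1$ this gives their asymptotic expansions as $\nu\to+\infty$, since the tail from the $n$-th term on is $O(\nu^{-n})$.

At $s=1$ we have $F_0+F_1=1$. At $s=0$, comparing coefficients gives $F_0+F_1={}_2F_1(\mu,1-\mu;c;\frac12)$. The formulas of Gauss and Bailey [AAR, Thms. 2.2.2 and 3.5.4] therefore give

$$(F_0+F_1)\big|_{s=-1}=\frac{\Gamma(c)^2}{\Gamma(c-\mu)\Gamma(c+\mu)},\qquad (F_0+F_1)\big|_{s=0}=\frac{\Gamma(\frac c2)\Gamma(\frac{c+1}2)}{\Gamma(\frac{c+\mu}2)\Gamma(\frac{c+1-\mu}2)}.$$

Let $Q(s)$ be $F_0+F_1$ divided by its value at $s=-1$. That value is even in $\mu$, so $Q(s)P_+$ still solves (7). We have $Q(-1)=1$. The duplication formula and Stirling's expansion give

$$Q(0)=\frac{\Gamma(\nu+\frac14-\frac\mu2)\,\Gamma(\nu+\frac34+\frac\mu2)}{\Gamma(\nu+\frac14)\,\Gamma(\nu+\frac34)}=\frac{\gamma_{\theta/2\pi}(\nu)\,\gamma_{1-\theta/2\pi}(\nu)}{\gamma_{1/4}(\nu)\,\gamma_{3/4}(\nu)}, \tag{8}$$

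$$Q(1)=\frac{\Gamma(c-\mu)\Gamma(c+\mu)}{\Gamma(c)^2}=\frac{\gamma_{\theta/\pi}(2\nu)\,\gamma_{1-\theta/\pi}(2\nu)}{\gamma_{1/2}(2\nu)^2}. \tag{9}$$

Equation (7) is invariant under $(s,J)\mapsto(-s,-J)$. Hence

$$R^0(s)=Q(s)P_++Q(-s)P_-$$

is a solution of (7) of the form $1+O(z)$.

**Step 2: the boundary conditions.** Let $R$ solve (1) near the segment. Then $C=(R^0)^{-1}R$ satisfies $zC'=\pi[J,C]/\cos(\pi s/2)$. Order by order in $z$, this forces $C$ to commute with $J$ and to be constant.

Since $Q(-1)=1$, we get $CP_+=R(-1)P_+$ and $CP_-=R(1)P_-$. Both are diagonal by Lemma 5. So $R=R^0C$ with $C$ diagonal.

**Step 3: $d=2$ and $-1\in G$.** Lemma 4 at $s=0$ identifies the Frobenius algebras. By (3) and (8), $R^0(0)=Q(0)$ is a scalar series times $R^{\mathcal X}$. This proves the proposition in this case.

**Step 4: $d=3$.** By Lemma 5, the matrices $\Theta$ and $R$ are block diagonal on the intersection of the odd walls. By Lemma 1, the even block of $R$ solves (1) for $Y$ at $t=2$, with normalized idempotents $2e_\sigma$.

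An element $h\in\hat G$ acts on $\mathbb C^3$ with eigenvalues $1,e^{\pm2i\theta}$. So $\sqrt{3-\chi_V}=2\sin\theta$, and $\kappa\cos\frac\theta2=i\sin\theta$. At $t=2$, identify the class function $b$ on $G$ with $b(1)\mathbf 1_1+\frac12\sum_{[h]\ne1}b(h)\mathbf 1_h$. The Chen–Ruan product is then convolution, and the pairing is $\frac18$ of the standard one. The definition of $L$ reads $f^*L(b)=b\cos\frac\theta2$.

By (6), this map sends the normalized idempotent $\sqrt8\,\chi_\sigma$ to $2e_\sigma(1)$. So $L$ is an isomorphism of Frobenius algebras. By (9), the even block $Q(1)$ of $R^0(1)$ is a scalar series times (3) at $t=2$. Thus one solution of (1) for $Y$ has the required form, and hence all do.

**Step 5: $d=2$ and $-1\notin G$.** Then $G$ is cyclic of odd order. By [CCIT, Appendix], $L$ and $q(x)$ identify the two Frobenius manifolds. The claim follows from (T2) for $\mathcal X$ and the uniqueness of solutions of (1). ∎

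## 5. Removing the diagonal constants

Now let $d\in\{2,3\}$, and let $R^Y$ be the $R$-matrix of $\Omega^Y$ given by (T1). We show that $D=1$ for this solution.

### 5.1 The large radius limit

The fixed locus $Y^T$ consists of isolated points and at most one of the curves $C_\rho$. Indeed, on a surface a fixed curve has normal weight $2t$, so its attracting cell is open and the curve is unique. The threefold case follows by using $f$.

Let $m_{F,j}t$ be the normal weights of a fixed component $F$. Since $Y$ is crepant, $\sum_jm_{F,j}=d$.

If there is a fixed curve $C_0$, let $q_0$ be its Novikov variable, $\phi_0$ the dual class, and $q'$ the remaining variables. Put

$$\mathcal P=\mathbb C[[q_0^{1/4},q']][q_0^{-1}].$$

Otherwise put $q'=q$ and $\mathcal P=\mathbb C[[q]]$, and ignore the statements about $C_0$ below.

By virtual localization, $\Omega^Y|_{q'=0}$ is the direct sum of the theories of the components $F$, twisted by the inverse Euler classes of their normal bundles.

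Let $S=1+O(q)$ be Givental's fundamental solution. Its coefficients are rational in $(t,z)$, and

$$z\,\partial_aS=(a*)\,S-S\,(a\cup). \tag{10}$$

**Lemma 7.** *The normalized idempotents and all $R^Y_k$ are defined over $\mathcal P$ and converge for small $q$ with $q_0\neq0$. The substitution $q_0^{1/4}\mapsto iq_0^{1/4}$ exchanges the two idempotents belonging to $C_0$. Moreover*

$$\det R^Y=\prod_F\prod_j\gamma_0(m_{F,j}\nu)^{\chi(F)}. \tag{11}$$

*Proof.* The splitting $\bigoplus_FH^*(F)$ at $q=0$ lifts to a convergent splitting of the quantum ring. Consider the discriminant of the rank two factor.

At $q_0=0$, equation (10) shows that $\phi_0*$ is conjugate to $\phi_0\cup$, which is not diagonalizable. So the discriminant is divisible by $q_0$.

At $q'=0$, let $p$ be the point class of $C_0$. Then $\eta(p,p)=0$, and the degree one invariant $\langle p,p,p\rangle$ is a nonzero inverse Euler class. So $p*p=\alpha+\beta p$, where $\alpha$ has a simple zero at $q_0=0$ and $\beta=O(q_0)$. Hence the discriminant is $q_0$ times a unit.

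This proves the statements about idempotents. By (T1), $R^Y$ is defined over $\mathcal P$. Convergence follows inductively from (2): a formal series converges if it is a quotient of convergent series, or if its logarithmic derivatives $q_\rho\partial/\partial q_\rho$ converge.

Since $\det R^Y$ is constant, we compute it at $q'=0$. Isolated points contribute as stated, by Mumford's formula.

For $C_0$, split the normal bundle into line bundles and introduce a second torus rotating $C_0$, with parameter $\lambda$. The twisted theory is defined over $\mathbb C[[\lambda,q_0]]$. By (T1), its $\det R$ lies in this ring with the discriminant inverted. It can therefore be specialized to either $q_0=0$ or $\lambda=0$.

This determinant is independent of $q_0$. At $q_0=0$ it is the product of Mumford's series at the two fixed points. The tangent factors $\gamma_0(\lambda\nu)$ and $\gamma_0(-\lambda\nu)$ cancel, and setting $\lambda=0$ gives (11). ∎

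### 5.2 The shift operator

Restore $t$ by homogeneity, and let $\tau$ be the substitution $t\mapsto t+z$, so that $\tau\nu=\nu-1$. Define

$$[x]_m=\prod_{k=0}^{m-1}(x+kz)\quad(m>0),\qquad [x]_m=\prod_{k=m}^{-1}(x+kz)^{-1}\quad(m<0).$$

We use the shift operator of Okounkov–Pandharipande and Braverman–Maulik–Okounkov. We take it in the form of [Ir, §3, Thm. 3.14, Cor. 3.15], with $z$ replaced by $-z$. The hypotheses there hold because $Y$ is projective over the cone $V/G$, which $T$ contracts. The result is as follows.

*There is an operator $\mathbb S$ on the unlocalized module $H_T^*(Y)[z][[q]]$ such that, on $H^*(Y^T)\otimes\mathbb C(t,z)[[q]]$,*

$$\mathbb S=S\circ\Big(\bigoplus_Fq^{\sigma_F}\prod_j[n_{F,j}+m_{F,j}t]_{m_{F,j}}\Big)\circ\tau\circ S^{-1}. \tag{12}$$

*Here the $\sigma_F$ are curve classes and the $n_{F,j}$ are the ordinary Chern roots of the normal bundle. The operator $\mathbb S$ commutes with $z\partial_a-a*$ whenever $a\in H^2_T(Y)$ vanishes at a point of the fixed component with open attracting cell.*

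We use these lifts of divisor classes for the rest of the section. By (12), $\mathbb S$ is homogeneous of degree $d$.

Put

$$K=e^{-1}(1-1/\nu)^{1-\nu}\in1+\nu^{-1}\mathbb C[[\nu^{-1}]].$$

Stirling's expansion and $\Gamma(x+1)=x\Gamma(x)$ give

$$[mt]_m\;\tau\big(t^{1/2}\gamma_0(m\nu)\big)=(mtK)^m\;t^{1/2}\gamma_0(m\nu)\qquad(m\in\mathbb Z\setminus0), \tag{13}$$

$$(t+wz)\;\tau\big(t^{1/2-w}\gamma_w(\nu)\big)=tK\;t^{1/2-w}\gamma_w(\nu). \tag{14}$$

Let $v_i$ be the columns of $\Psi R^Y$. They are homogeneous of degree $d/2$. Write $t\,\ell_i(a)$ for the eigenvalue of $a*$ on $e_i$, so that $\ell_i$ is a closed one-form in $q$. Equation (1) says

$$z\,\partial_av_i=\big(a*{}-t\,\ell_i(a)\big)v_i. \tag{15}$$

**Proposition 8.** *We have $\mathbb Sv_i=y_i\,(tK)^d\,v_i$, where $y_i\ne0$ depends only on $q$ and satisfies $dy_i=-\ell_iy_i$.*

*Proof.* Write $\mathbb Sv_i=\sum_jc_{ji}v_j$. Applying $\mathbb S$ to (15) gives

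$$z\,dc_{ji}+\big(t(\ell_i-\ell_j)+z\ell_i\big)c_{ji}=0.$$

For $j\ne i$, the term of lowest order in $z$ shows that $c_{ji}=0$. For $j=i$ we get $c_{ii}=y_i(q)\,t^dc_i(\nu)$ with $dy_i=-\ell_iy_i$. This is nonzero by (12). It remains to show that each $c_i$ is a constant multiple of $K^d$.

*Isolated fixed points.* Let $v=\sum_kv^{(k)}z^k$ be the column belonging to an isolated point $F$, with $v^{(0)}=e$ and form $\ell$. We claim that each $v^{(k)}$ is a power series in $q$. This holds for $k=0$.

For generic $a$, the operator $a*{}-t\ell(a)$ is invertible on $e^\perp$ at $q=0$. So the claim for $v^{(k)}$ and (15) imply the claim for the $e^\perp$-component of $v^{(k+1)}$. Equation (15) also gives

$$\partial_a\eta(v^{(k+1)},e)=\eta(v^{(k+1)},\partial_ae),$$

and $\partial_ae\in e^\perp$. An element of $\mathcal P$ all of whose derivatives $\partial_a$ lie in $\mathbb C[[q]]$ lies in $\mathbb C[[q]]$. The claim follows.

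Write $\ell=\ell|_{q=0}+d\varphi$ with $\varphi(0)=0$, and expand the coefficients of $S$ at $z=0$. By (10) and (15), the series $e^{t\varphi/z}v$ and $S\,v|_{q=0}$ satisfy the same recursion in powers of $q$. They have the same constant term, so they are equal.

The class $v|_{q=0}$ is supported at $F$, where it equals a constant times $\prod_jt^{1/2}\gamma_0(m_{F,j}\nu)$. Now (12), (13) and $\sum_jm_{F,j}=d$ show that $c_i$ is proportional to $K^d$.

*The fixed curve.* By the symmetry in Lemma 7, the two remaining series $c_i$ are proportional to each other. To find their product, take determinants in a basis of $H^*(Y^T)$.

By (10) and homogeneity, $\det S=e^{t\psi(q)/z}$ for some series $\psi$. So $\det S/\tau(\det S)$ depends only on $q$. By (11) and the localization formula for $\eta$,

$$\det(\Psi R^Y)=\text{const}\cdot\prod_F\prod_j\big(t^{1/2}\gamma_0(m_{F,j}\nu)\big)^{\chi(F)}.$$

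Then (12) and (13) show that $\prod_ic_i$ is proportional to $K^{d\chi(Y)}$. So the square of each remaining $c_i$ is proportional to $K^{2d}$, which finishes the proof. ∎

### 5.3 Rigidity at the orbifold point

Let $M$ be the Zariski open subset of the torus where the quantum product of $Y$ is regular and semisimple. It contains $q^{\rm o}$ by Proposition 6.

**Proposition 9.** *After continuation along any path in $M$ from the region of small $q$ to $q^{\rm o}$, we have $R^Y(q^{\rm o})=R^{\mathcal X}$.*

*Proof.* In the basis $L(\mathbf 1_h)$ of $H_T^*(Y)$, write $\mathbb S=A\circ\tau$, with $\tau$ now acting on coordinates in this basis. The entries of $A$ are polynomials in $(t,z)$ of bounded degree. If $M_a$ is the matrix of $a*$, then

$$z\,\partial_aA=M_aA-A\,\tau(M_a).$$

This linear system has logarithmic poles at $q=0$. So $A$ converges, continues along the path, and remains polynomial in $(t,z)$. Proposition 8 continues too, and the $y_i$ stay nonzero.

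Now evaluate at $q^{\rm o}$. Let $\mathsf X=(\chi_\rho(h))_{h,\rho}$ be the character table. Define diagonal matrices $\mathcal G$ and $\Delta$ by

$$\mathcal G_h=\prod_jt^{1/2-w_j(h)}\gamma_{w_j(h)}(\nu),\qquad \Delta_h=\prod_j\big(t+w_j(h)z\big).$$

By Proposition 6 and homogeneity, $\Psi R^Y=\mathcal G\,\mathsf X\,D(\nu)$ with $D$ diagonal. By (14), $\Delta\,\tau(\mathcal G)=(tK)^d\mathcal G$. So Proposition 8 becomes

$$A\Delta^{-1}=\mathcal G\,\mathsf X\Lambda\mathsf X^{-1}\mathcal G^{-1},\qquad \Lambda=\operatorname{diag}(y_i)\,D(\nu)\,D(\nu-1)^{-1}. \tag{16}$$

*We claim that $\Lambda$ is scalar.* Put $t=1$ in (16). The left side is rational in $\nu$, so the entries of $\Lambda$, being its eigenvalues, are algebraic over $\mathbb C(\nu)$.

Suppose $(\mathsf X\Lambda\mathsf X^{-1})_{hh'}\ne0$. Then (16) shows that $r=\mathcal G_h/\mathcal G_{h'}$ is algebraic too. By (14), for some integer $k$,

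$$\frac{r(\nu)}{r(\nu-1)}=P(\nu):=\Big(\frac\nu{\nu-1}\Big)^k\prod_j\frac{\nu-w_j(h)}{\nu-w_j(h')}.$$

Let $n$ be the degree of $r$, and let $b(\nu)$ be the constant term of its monic minimal polynomial. Computing the minimal polynomial of $r(\nu-1)=r/P$ in two ways gives $P^n=b(\nu)/b(\nu-1)$.

So $P$ has as many zeros as poles in each class modulo $\mathbb Z$. Since $0\le w_j<1$, the elements $h$ and $h'$ have the same eigenvalues on $V$.

It follows that $\mathsf X\Lambda\mathsf X^{-1}$ commutes with multiplication by $\chi_V$. Equivalently, the diagonal matrix $\Lambda$ commutes with the adjacency matrix of the McKay graph of $V$. That graph is connected because $V$ is faithful. Hence $\Lambda$ is scalar.

*We claim that $\Lambda$ is constant.* We now have $A=\Lambda\Delta$, and $A$ is polynomial in $(t,z)$. Since $\Delta_1=t^d$, the scalar $\Lambda$ is a polynomial in $z/t$. For $h\neq1$, the entry $\Delta_h$ has degree $2$ in $z$ and total degree $d$. So $\Lambda$ has degree at most $d-2\le1$ in $z/t$.

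On the other hand $D(\nu)D(\nu-1)^{-1}=1+O(\nu^{-2})$, so $\Lambda$ has no linear term. Hence it is constant.

Thus $D(\nu)=D(\nu-1)$. For a series in $1+\nu^{-1}\mathbb C[[\nu^{-1}]]$ this forces $D=1$. ∎

## 6. Proof of the Theorem and consequences

By (T1) and Lemma 7, $\Omega^Y_{g,n}$ converges and continues along every path in $M$. By Propositions 6 and 9, any continuation to $q^{\rm o}$ has the same Frobenius algebra and $R$-matrix as $\Omega^{\mathcal X}$. So by (T1),

$$\Omega^Y_{g,n}(La_1,\dots,La_n)\big|_{q^{\rm o}}=\Omega^{\mathcal X}_{g,n}(a_1,\dots,a_n)$$

for all $g,n$. The divisor equation $\partial_a\Omega^Y_{g,n}=p_{1*}\Omega^Y_{g,n+1}(\dots,a)$ persists under continuation. Taylor's formula at $q^{\rm o}$ now gives the identity in the Theorem.

In particular, the germ at $q^{\rm o}$ does not depend on the path, so $\Omega^Y_{g,n}$ is single-valued on $M$. By (2), its coefficients are built from algebraic functions by finitely many ring operations, differentiations and integrations of closed one-forms. They therefore have moderate growth along the boundary of $M$. A single-valued holomorphic function on $M$ of moderate growth is rational. ∎

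Combining the Theorem with §2.3 gives closed formulas.

**Corollary 10 (the Bryan–Gholampour conjectures).** *Let $F_g^{\mathcal X}(x)$ be the genus $g$ primary potential of $\mathcal X$. For twisted classes $a,b,c$,*

$$\partial_a\partial_b\partial_cF_0^{\mathcal X}=\varepsilon\sum_{\beta}(La\cdot\beta)(Lb\cdot\beta)(Lc\cdot\beta)\,\frac{1+q(x)^\beta}{1-q(x)^\beta}.$$

*For $d=2$, $\varepsilon=t$ and $\beta$ runs over $\Phi^+$. For $d=3$, $\varepsilon=\frac14$ and $\beta$ runs, with multiplicity, over the nonzero images of $\Phi^+$ under $f_*$. For $d=3$ and $g\ge2$ we also have, up to an additive constant,*

$$F_g^{\mathcal X}=\frac{|B_{2g}|}{4g\,(2g-2)!}\sum_\beta\operatorname{Li}_{3-2g}\big(q(x)^\beta\big).$$

We also obtain the quantized crepant resolution conjecture, in the form stated in [BCR] following [CIT].

**Corollary 11.** *Fix a path to $q^{\rm o}$. There is a symplectic map $\mathbb U=L+O(z^{-1})$ of Givental spaces whose quantization carries the total descendant potential of $\mathcal X$ to the analytic continuation of that of $Y$, up to a constant factor.*

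*Proof.* Expand $\mathbf S^Y=S\exp(\sum_\rho\phi_\rho\log q_\rho/z)$ in $1/z$ and continue it along the path. Let $\mathbf S^{\mathcal X}(x)$ be the fundamental solution of $\mathcal X$, with $\mathbf S^{\mathcal X}(0)=1$. By the Theorem, $\mathbf S^Y(q(x))$ and $L\,\mathbf S^{\mathcal X}(x)$ solve the same differential equation. Hence

$$\mathbf S^Y(q(x))\,\mathbb U=L\,\mathbf S^{\mathcal X}(x),\qquad \mathbb U=\mathbf S^Y(q^{\rm o})^{-1}L.$$

The total descendant potential is $e^{F_1}\widehat{\mathbf S}^{-1}\mathcal A$, where $\mathcal A$ is the total ancestor potential [Gi, Thm. 5.1]. The Theorem identifies both $\mathcal A$ and $dF_1$ on the two sides. Quantization is multiplicative on series in $1/z$, so the result follows. ∎

Since the Theorem is an identity of classes, it remains true after multiplication by Hodge classes. It therefore also holds for $[\mathbb C^2/G]\times\mathbb C$, with any nonzero weight on the last factor. Together with the polyhedral case, this covers every finite subgroup of $SU(3)$ satisfying the hard Lefschetz condition [BG2].
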